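# On Hölder Exponents in Gauss's Theorem for Surfaces of Arbitrary Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exponents $\alpha$ for which Gauss's theorem on the spherical image holds for $C^{1,\alpha}$ isometric immersions into $\mathbb R^3$. We find $\alpha_0<2/3$ for which the following statements hold, with no assumption on the sign of the curvature: (a) the Gauss map satisfies the degree formula for every $C^2$ metric; (b) for every smooth metric, the area of the spherical image is bounded by the total absolute curvature; (c) very weak solutions of the Monge–Ampère equation with bounded right-hand side satisfy the chain rule. Thus the Nash–Kuiper theorem fails in $C^{1,\alpha_0}$ on every compact oriented surface. Moreover, no closed oriented surface with total positive curvature below $4\pi$, and in particular no hyperbolic one, has an isometric immersion of this class.

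## 1. Introduction and Main Results

Gauss's theorem identifies the signed area of the spherical image of a smooth surface with the integral of its intrinsic curvature. It underlies the rigidity theory of surfaces and thin shells. By the work of Nash and Kuiper [17, 13], it fails for $C^1$ isometric immersions. Finding the Hölder exponent at which it is restored is a long-standing problem, and $1/2$ is the conjectured threshold [10].

Let $(\Sigma,g)$ be an oriented surface with Gaussian curvature $\kappa$, and let $u\in C^{1,\alpha}(\Sigma,\mathbb R^3)$ be an isometric immersion with unit normal $n$. Gauss's theorem takes the form
$$\int_V\varphi(n)\,\kappa\,dA=\int_{S^2}\varphi(\xi)\deg(n,V,\xi)\,d\xi\tag{1.1}$$
for open $V\Subset\Sigma$ and $\varphi\in C_c^\infty(S^2\setminus n(\partial V))$.

Borisov [3] proved that $u$ has bounded extrinsic curvature when $\kappa>0$ and $\alpha>2/3$. Conti, De Lellis and Székelyhidi [7] derived (1.1) for $\alpha>2/3$ from a commutator estimate in the spirit of [6]. De Lellis and Pakzad [9] treated flat metrics in the little Hölder class $c^{1,2/3}$, and Pakzad [19] treated nonnegative curvature. See [15, 18] for Sobolev versions and [14] for the Monge–Ampère equation. In the other direction, the Nash–Kuiper theorem holds for $\alpha<1/3$ [4]; a recent account is in [12].

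The exponent $2/3$ comes from a cubic error term. It cannot be lowered by treating $n$ as an arbitrary Hölder map. Indeed, for every $\alpha<2/3$, the construction of Wenger and Young [21] gives planar $C^\alpha$ maps with zero distributional Jacobian and nonzero degree. We show that the gradient structure removes this obstruction, whatever the curvature.

**Theorem 1.1.** *There is an absolute constant $\alpha_0<2/3$ such that (1.1) holds for every $C^2$ metric and every isometric immersion of class $C^{1,\alpha_0}$.*

Formula (1.1) allows cancellation, so it does not by itself bound the spherical image. The next theorem does. For curvature of variable sign we know of no earlier proof, even when $\alpha>2/3$.

**Theorem 1.2.** *Let $g$ be smooth and let $u$ be an isometric immersion of class $C^{1,\alpha_0}$. Then, for every compact $K\subset\Sigma$,*
$$|n(K)|\le\int_K|\kappa|\,dA.\tag{1.2}$$
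*In particular, $u$ has locally bounded extrinsic curvature in the sense of Pogorelov [20].*

Both theorems rest on a result for the very weak Hessian
$$\operatorname{Det}\nabla^2v=-\tfrac12\operatorname{curl}\operatorname{curl}(\nabla v\otimes\nabla v).$$
A subscript $r$ denotes mollification at scale $r$.

**Theorem 1.3.** *Let $\Omega\subset\mathbb R^2$ be open and $v\in C^{1,\alpha_0}(\Omega)$. Suppose that $f=\operatorname{Det}\nabla^2v$ satisfies $|f_r|\le Cr^{3\alpha_0-2}$ locally, as it does when $f$ is bounded. Then, for every smooth $\varphi(P,\xi)$ with compact support in $P\in\Omega$,*
$$\lim_{r\to0}\int\varphi(P,\nabla v_r)\det\nabla^2v_r\,dP=\langle f,\varphi(\cdot,\nabla v)\rangle.\tag{1.3}$$

Theorems 1.1 and 1.2 have the following consequences.

**Theorem 1.4.** *Let $(\Sigma,g)$ be a smooth compact oriented surface.*

*(i) Some strictly short immersion of $\Sigma$ is not a uniform limit of $C^{1,\alpha_0}$ isometric immersions.*

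*(ii) If $\Sigma$ is closed and has a $C^{1,\alpha_0}$ isometric immersion, then $\int_\Sigma\kappa^+dA\ge4\pi$. In case of equality, every point with $\kappa>0$ is mapped to the boundary of the convex hull of the image.*

The constant $\alpha_0$ comes from a compactness argument. We do not compute it, and we do not reach $1/2$.

Our starting point is an idea of Chen and Yao [5]. To bound the thickness exponent of a clamped ruled shell, they integrate the nonlinear strain along a ruling. The linear part is then a derivative, while the quadratic part has a sign. This estimate leads them to a regime governed by a linear problem.

We use the same two steps. No rulings are given here, so we construct approximate ones from level sets of a slope. The estimate along them is Theorem 3.1, and the linear problem is (4.1). Our identities on level sets are forms of the partial Legendre transform and of the kinetic formulation [16]. The use of positivity in Lemma 4.2 is akin to Dafermos's argument [8]. The rotation used for Theorem 1.2 is due to Kirchheim and appears in this setting in [14].

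Sections 2 and 3 contain the preparatory estimates. Section 4 proves the four theorems.

## 2. Truncations of the Slope

Put $c=10^{-5}$. A number $0<\delta<10^{-2}$ will be fixed in Proposition 4.1. Set
$$\varepsilon=c\delta/20,\qquad \alpha_0=2/3-\varepsilon/6.$$

Up to and including that proposition, the data $v,E,f$ below are smooth. Let $r>0$ be small, let $Q$ be an open coordinate square of side at most $1$, and write $\nabla v=(p,q)$. For a symmetric matrix field $E$, put
$$a=a_1dx+a_2dy,\qquad a_i=\partial_xE_{i2}-\partial_yE_{i1},\qquad F\,dx\wedge dy=a\wedge dq.$$
We call $F$ the *flux*. Assume that $|f|\le r^{-\varepsilon}$ on $\mathbb R^2$ and that, in $Q$,
$$\det\nabla^2v=f+\partial_xa_2-\partial_ya_1,\tag{2.1}$$
$$[\nabla v]_{3/5}\le1,\quad|\nabla^2v|\le r^{-2/5},\quad|E|\le r^{6/5},\quad|a|\le r^{1/5},\quad|F|\le r^{-\varepsilon}.\tag{2.2}$$
In the application $v$ is a mollification, and $F$ measures the failure of (1.3).

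Let $\pi(x,y)=(x,q(x,y))$. A *box* is an open rectangle $B=I\times J$ in the $(x,t)$-plane. A *cell* over $B$ is a component $U$ of $\pi^{-1}(B)$ whose closure lies in $Q$. Let $H_U(x)$ be the convex hull of the vertical section of $U$ at $x$. The union of these segments is the *hull* of $U$.

**Lemma 2.1.** *Let $U$ be a cell over $I\times(s,s')$. There is a continuous function $q_U$ on $I\times\mathbb R$ that equals $q$ on $U$ and takes only the values $s,s'$ elsewhere.*

*If $q>s$ on a connected subset $\Gamma$ of the strip that meets $U$, then $q_U>s$ on $\Gamma$. The same holds with $q$ replaced by $q_{U^*}$, for a cell $U^*\supset U$ over a larger box. The analogous statements hold for $q<s'$.*

*Proof.* For $\phi\in C_c^\infty(s,s')$, the form $\phi(q)1_U\,dq$ is smooth and closed on the strip. Normalize its primitive to equal $s+\int_s^q\phi$ on $U$, and let $\phi\uparrow1$. The limit is $q_U$, and it is locally constant off $\overline U$.

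The set $\Gamma\cap\{q_U=s\}$ misses $\overline U$, so it is both open and closed in $\Gamma$. It is therefore empty. ∎

The function $q_U$ is constant near $y=+\infty$ and near $y=-\infty$. We call $U$ a *ridge* if these constants differ, and an *increasing* ridge if the upper one is larger. For almost every $(x,t)\in B$, define the signed sum
$$\sigma_U[h](x,t)=\sum_{P\in U,\ \pi(P)=(x,t)}\operatorname{sign}q_y(P)\,h(P).$$
On an increasing ridge the signs alternate and add up to $1$. Hence
$$|\sigma_U[h](x,t)-h(x,y)|\le2\int_{H_U(x)}|h_y|\,dy\qquad\text{for }y\in H_U(x).\tag{2.3}$$
Since $\sigma_U[1]$ is additive, a ridge contains a ridge over every smaller box. By (2.2), each section of a ridge with $|J|=2\theta$ has length at least $\theta^2$.

Fix a strip $I'\times\mathbb R$ with $I'\subset I$, and let $s\in J$. A point $P$ with $q_U(P)>s$ is *trapped above $s$* if some path in the strip joins a point directly below $P$ to a point directly above $P$, without meeting the component of $\{q_U>s\}$ that contains $P$.

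By the Jordan curve theorem, one of the two components of $\{q_U>s\}\setminus\{x=x(P)\}$ adjacent to such a point stays away from the ends of $I'$. We call such a component a *dead end*. Trapping below $s$ is defined symmetrically.

Next, put
$$d(\theta)=r^{-\varepsilon}(r^{2c}/\theta)^\delta,\qquad X(\theta)=(\theta^3/d(\theta))^{1/2}.$$
For $\theta\le r^c$ we have $\theta^\delta\le d(\theta)\le\theta^{-\delta}$. A *natural box of size $\theta$* has half-sides $X(\theta)$ and $\theta$. We want to prove the following bound.

> $(F_\theta)$ For every natural box $B$ of size $\theta$, every cell $U$ over $B$, and every Lipschitz $\phi$ vanishing on $\partial B$ with $X(\theta)|\phi_x|+\theta|\phi_t|\le1$,
> $$\Big|\int_U\phi(\pi)F\Big|\le d(\theta)|U|.$$

By (2.2), this holds for $\theta\le r^{2c}$.

To *normalize at size $\theta$*, take $X=(1+o(1))X(\theta)$ and $b>0$, and substitute
$$x=x_0+X\hat x,\qquad y=y_0+y_1x+b\hat y,\qquad v=t_0y+v_0+v_1x+\theta b\,\hat v.$$
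Equation (2.1) keeps its form. If $A$ is the linear part of the change of coordinates, then
$$\hat E=\frac{A^TEA}{(\theta b)^2},\qquad\hat f=\frac{X^2f}{\theta^2},\qquad\hat a_2=\frac{Xa_2}{\theta^2},\qquad\hat F=\frac{X^2F}{\theta^3}.$$

For $r^{1/100}\le\theta\le r^c$, both $\hat f$ and $\hat a_2$ are $o(1)$, uniformly as $r\to0$. If also $\theta^2\le b\le C$ and $|y_1|\le C/X$, then $|\hat E|(1+|\nabla\hat q|)=o(1)$. We use $E$ only when normalizing on a ridge, where these conditions can be met. Hats are omitted from now on.

**Lemma 2.2.** *Assume $(F_{\theta'})$ for all $\theta'\le\theta/2$, and normalize at size $\theta$. Let $\mathcal V$ be a union of cells over a box $B$, and let $\phi$ be Lipschitz and vanish on $\partial B$. If $0<\ell\le1/2$ is smaller than the half-sides of $B$, then*
$$\Big|\int_{\mathcal V}\phi(\pi)F\Big|\le C\ell^{-\delta}\Big(\int_{\mathcal V}|\phi(\pi)|+\ell\operatorname{Lip}(\phi)|\mathcal V|\Big),\tag{2.4}$$
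*with an absolute constant $C$.*

*Proof.* Cover $\overline B$, with bounded overlap, by closed natural boxes of size $\ell\theta$ contained in $\overline B$. Take an adapted Lipschitz partition of unity. Its members need not vanish on $\partial B$, because $\phi$ does. Apply $(F_{\ell\theta})$ to each piece and each cell, and sum. ∎

**Lemma 2.3.** *Let $\psi$ have bounded support in $y$ and be given locally as $\Psi(q)$, with compatible smooth functions $\Psi$. Then $m(x)=\int\psi\,dy$ satisfies*
$$m''=-\int\Psi'''(q)F\,dy-\int\Psi''(q)f\,dy-\partial_x\int\Psi''(q)a_2\,dy.\tag{2.5}$$

*Proof.* Since $q_x=p_y$,
$$\partial_x^2\Psi(q)=\partial_y(\Psi'(q)p_x)-\Psi''(q)\det\nabla^2v.$$
Insert (2.1) and integrate by parts. ∎

## 3. Pointwise Rigidity Estimates of Ridges

In this section $r^{1/100}\le\theta\le r^c$, and $(F_{\theta'})$ holds for $\theta'\le\theta/2$. The two lemmas are stated in normalized variables. Their constants depend only on the boxes and levels involved.

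Fix $s<s'$. Choose a smooth $\Phi$ that vanishes on $(-\infty,s]$, with $\Phi'''\ge0$ nonzero and supported in $(s,s')$. On $[s',\infty)$ it equals a quadratic polynomial $\Pi$, which is comparable to $1+t^2$ on all of $\mathbb R$.

**Lemma 3.1.** *Let $U$ be a cell over $I\times J$, let $s,s'\in J$, and let $x_0\in I'\subset I$. Let $Y$ be the union of the dead ends of $\{q_U>s\}$ to the right of $x_0$, and put $Y_0=Y\cap\{q_U<s'\}$. Define*
$$\psi=\Phi(q)\ \text{on }Y\cap U,\qquad\psi=\Pi(q)\ \text{on }Y\setminus U,\qquad\psi=0\ \text{elsewhere}.$$
*Then $m(x)=\int\psi\,dy$ satisfies*
$$m(x_0+)=-\int_{Y_0}(x-x_0)\Phi'''(q)F+o(1)|Y_0|.\tag{3.1}$$

*Consequently, if $\mathcal T$ is the set of points trapped above $s$ at which $q_U\ge s'$, then*
$$\int_{\mathcal T\cap\{x=x_0\}}(1+q^2)\,dy\le C\,|U\cap\{x\in I',\ s<q<s'\}|.\tag{3.2}$$
*The analogous bound holds for points trapped below a level.*

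*Proof.* For each dead end, the mass vanishes near the right end of $I'$. Test (2.5) with $(x-x_1)_+$, where $x_1\ge x_0$. The flux acts only on $Y_0$, since $\Pi'''=0$.

The set $Y_0$ is a union of cells over a box that extends to the right of $I'$. We may therefore cut off the test function beyond $I'$ and apply (2.4). The flux term is at most $C|Y_0|$. The other terms are $o(1)(|Y_0|+\sup m)$.

Thus $\sup m\le C|Y_0|$, and (3.1) follows. Adding the estimates for the two sides of $x_0$ gives (3.2). ∎

We now introduce an in-plane displacement. Let $H_{yy}=f$, with $H=H_y=0$ on $y=0$. By (2.1), the field
$$S=\tfrac12\nabla v\otimes\nabla v+E+H\,e_1\otimes e_1$$
satisfies $\operatorname{curl}\operatorname{curl}S=0$. Hence $S=-\operatorname{sym}\nabla(\omega,W)$ in $Q$. Put $W^t=W+tv-t^2y/2$. Direct differentiation gives
$$\partial_yW^t=-\tfrac12(q-t)^2-E_{22},\qquad d(\partial_xW^t+E_{12})=-(q-t)\,dp-a+H_y\,dx.\tag{3.3}$$

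For two points $P,P'$, write $[h]=h(P')-h(P)$. The *slack* of their chord is
$$\Delta(P,P')=\frac12\int_0^1\Big(\frac{d}{d\tau}v(P+\tau(P'-P))-[v]\Big)^2d\tau\ge0.$$
It is unchanged when an affine function is added to $v$. Integrating the strain along the chord, as in [5], we find on bounded sets
$$\Delta(P,P')=-[\omega][x]-[W][y]-\tfrac12[v]^2+o(1).\tag{3.4}$$

**Lemma 3.2.** *Let $B\Subset B^*$. Let $U$ be a cell over $B$, contained in a cell $U^*$ over $B^*$ with $|U^*|\le1$. Then*
$$\int_{H_U(x)}(1+q^2)\,dy\le C\qquad\text{for all }x.\tag{3.5}$$

*If $U$ is an increasing ridge, each of $y$, $v$, $W$ differs on $U$ from an affine function of $x$ by at most $C$. The corresponding signed sums do so too. For the assertion about $W$, we assume that $y=0$ is at bounded distance from $U$.*

*Proof.* Let $\chi\ge0$ be a cutoff in the level range of $B^*$. Apply (2.5) to $\psi=\chi(q)1_{U^*}$, and test with $\eta(x)|x-x_0|$, where $\eta$ is a cutoff. By (2.4),
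$$\int\chi(q)1_{U^*}\,dy\le C\tag{3.6}$$
on each vertical line over $B$.

A point of the hull of $U$ at which $q_{U^*}$ is outside the level range of $B$ is trapped by a path in $U$. Thus (3.2) and (3.6) prove (3.5).

For an increasing ridge, write $\sigma=\sigma_U$ and let $\pi_\#$ denote push-forward. As distributions on $B$,
$$\begin{gathered}\partial_t\sigma[y]=\pi_\#1_U,\qquad\partial_t\sigma[v-ty]=-\sigma[y],\qquad\partial_t\sigma[W^t]=\sigma[v-ty]+o(1),\\ \partial_x^2\sigma[v-ty]=\pi_\#(1_U\det\nabla^2v),\qquad\partial_x^2\sigma[W^t]=-\pi_\#(1_UF)+o(1).\end{gathered}\tag{3.7}$$
The errors are small against bounded Lipschitz test functions.

The first line follows by integration by parts in $y$. For the second, integrate by parts twice along a regular level curve $\{q=t\}$, and then integrate in $t$. On that curve $d(v-ty)=p\,dx$, and (3.3) applies to $W^t$. The term $\sigma[H_y]$ is $o(1)$ by (2.3).

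Test (3.7) with a bump in $t$ times the Green function of an interval in $x$. By (2.1) and (2.4), the averages in $t$ of $\sigma[y]$, $\sigma[v-ty]$ and $\sigma[W^t]$ are within $C$ of affine functions of $x$. By (2.3) and (3.5), these averages are within $C$ of the values on the hull. Treating $y$, $v$ and $W$ in this order completes the proof. ∎

The next estimate says that a ridge behaves like a ruling. It is stated in the original variables.

**Theorem 3.1.** *Let $r^{3c}\le\theta\le r^c$. Let $U$ be a ridge over a natural box $B=I\times J$ of size $\theta$. Suppose that $U$ lies in a cell over $2B$ of area at most $X(\theta)b$. Then*
$$\Delta(P,P')\le C(\theta b)^2\tag{3.8}$$
*for all $P,P'\in U$ over the middle half of $I$.*

*Proof.* We may assume $\theta^2\le b\le C$. Fix a large constant $L$, and put $\theta_k=\theta L^{-k}$ and $X_k=X(\theta_k)$.

**1.** Cover a neighborhood of the middle half of $I$ by intervals $I_i$ of half-length $X_1$, whose centers $x_i$ are spaced $X_1/4$ apart.

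The interval $J$ contains about $L/2$ disjoint intervals of length $4\theta_1$. By (3.5), over $2I_i$ one of them carries at most $C_0X_1b/L$ of the area of $U$. Thus $U$ contains a ridge $U_i$ over a natural box with base $I_i$, satisfying the hypothesis with $b_1=C_0b/L$.

Repeat this construction, with $b_k=(C_0/L)^kb$. Let $T_k$ be the supremum of $\Delta/X_k^2$ over the ridges of generation $k$ and pairs of points over their middle halves.

**2.** Normalize on $U$. By Lemma 3.2, we can arrange that $|y|+|v|+|W|\le C$ on $U$. Then (3.4) gives
$$|[\omega][x]+\Delta|\le C\qquad\text{for pairs of points in }U.\tag{3.9}$$

Choose $P_i^\pm\in U_i$ over $x_i\pm X_1/4$. In normalized units,
$$\omega(P_i^-)-\omega(P_i^+)\le CT_1X_1+C/X_1.$$
The point $P_i^+$ lies to the right of $P_{i+1}^-$. Since $\Delta\ge0$, (3.9) also gives
$$\omega(P_i^+)-\omega(P_{i+1}^-)\le C/X_1.$$

Suppose $x(P)\le x(P')$. Start the chain slightly to the left of $P$ and end it slightly to the right of $P'$. The two end comparisons have the same form as the last inequality. Summing gives
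$$\omega(P)-\omega(P')\le CT_1+C/X_1^2.$$
Use (3.9) again and return to the original variables. The same argument in each generation yields
$$T_k\le C_1T_{k+1}+C_L(\theta_kb_k/X_k)^2,\tag{3.10}$$
where $C_0$ and $C_1$ do not depend on $L$.

**3.** The last term in (3.10) is $C_L(\theta b/X_0)^2(C_0^2L^{-1+\delta})^k$. For large $L$, these terms are summable after multiplication by $C_1^k$.

Each ridge of generation $k$ lies within $Cb_k$ of a line. Thus the largest height $h_k$ of these ridges satisfies
$$h_{k+1}\le Cb_k+(X_{k+1}/X_k)(h_k+Cb_k).$$
Their diameters are therefore at most $C_L(C_0/L)^k$. By (2.2), $\Delta\le C|P-P'|^{16/5}$. Hence, for large $L$,
$$C_1^kT_k\le C_LL^{-k/10}X_0^{-2}.$$

Stop when $L^{-k}$ is comparable to $\theta^{60}$. All sizes used exceed $r^{1/100}$, and the last bound is at most $C_L(\theta b/X_0)^2$. Iterating (3.10) proves (3.8). ∎

## 4. Proofs of Main Results

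We first show that $(F_\theta)$ passes from small sizes to larger ones. Lemmas 4.1–4.4 analyze a hypothetical sequence of counterexamples.

An *admissible sequence* consists of:

- numbers $\delta_j,r_j\to0$ and data satisfying (2.1)–(2.2);
- sizes $r_j^{2c+o(1)}\le\theta_j\le r_j^c$ such that $(F_\theta)$ holds for $\theta\le\theta_j/2$;
- variables normalized at size $\theta_j$, and a box $B$ fixed in these variables;
- unions $\mathcal V_j$ of cells over $B$, with $|\mathcal V_j|\le1$.

We pass to subsequences freely, so that on $B$
$$\pi_\#1_{\mathcal V_j}\to\rho,\qquad\pi_\#(F1_{\mathcal V_j})\to\gamma.$$
Let $j\to\infty$ and then $\ell\to0$ in (2.4). This gives $|\gamma|\le C\rho$ with an absolute constant. It also shows that the convergence holds against Lipschitz functions vanishing on $\partial B$. By (2.5), $\rho_{xx}=\gamma_{ttt}$.

A *family* is obtained by selecting, for each $j$, cells in $\mathcal V_j$ over a fixed sub-box. It is *null* if its limit $\rho$ is zero. An admissible sequence is *uniform* if its limit $\rho$ is nonzero and there is $\lambda>0$ such that $\gamma=\lambda\rho$ for each of its families. Every such family then satisfies
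$$\rho_{xx}=\lambda\rho_{ttt}.\tag{4.1}$$
This operator is semi-elliptic, so its distributional solutions are smooth [11, Section 11.1].

**Lemma 4.1.** *If some admissible sequence has $\gamma\ne0$, then a uniform sequence exists.*

*Proof.* Let $\lambda\in(0,\infty)$ be the supremum of $|\gamma(\phi)|/\rho(\phi)$, taken over all admissible sequences and all $0\le\phi\in C_c(B)$ with $\rho(\phi)>0$. Replacing $v$ by $-v$ changes the sign of $F$. So, for each $k$, some sequence and some $\phi$ satisfy
$$(\lambda\rho-\gamma)(\phi)<\rho(\phi)/k.$$

Take small boxes $B_i$ with half-sides $\ell^{3/2},\ell$ and bounded overlap, whose concentric halves cover $\operatorname{supp}\phi$. Sum over the boxes, using the values of $\phi$ at their centers as weights. For small $\ell$, one of them must satisfy
$$\rho(\overline{B_i})+k(\lambda\rho-\gamma)(\overline{B_i})<C\rho(\tfrac12B_i).$$

Normalize on this box at size $\ell\theta_j$, rescale the area, and choose $j=j(k)$ large. The diagonal sequence is admissible, with $\rho\ne0$ and $\gamma=\lambda\rho$.

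Any of its families satisfies $\gamma\le\lambda\rho$, and so does the complementary family. Both inequalities are therefore equalities. ∎

**Lemma 4.2.** *A uniform sequence over $B$ has the following properties.*

*(i) A family whose limit $\rho$ vanishes near the top side of its box is null.*

*(ii) Consider a family over $I\times J$, where $I$ is compactly contained in the base of $B$. For $s<s'$ in $J$, the sets $\mathcal T$ of Lemma 3.1 satisfy*
$$\sum_U\int_{\mathcal T}(1+q^2)\to0.$$

*(iii) Let $B_1=I_1\times(s_1,s_2)\subset B_2\Subset B$. Consider those cells $U$ over $B_1$ that lie in a bounded component of*
$$\{q_{U^*}>s_1\}\cap(I_1\times\mathbb R),$$
*where $U^*\supset U$ is the cell over $B_2$. These cells form a null family.*

*Proof.* (i) Test (4.1) with $\eta(x)e^{kt}\chi(t)$. Here $\chi\ge0$ vanishes near the bottom level and equals $1$ above an arbitrary interior level $s$. The function $\eta\ge0$ is a $\cos^4$ bump, so that $\eta''\ge-C\eta$. We obtain
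$$(\lambda k^3-C)\int\eta e^{kt}\chi\,\rho\le Ck^2e^{ks}.$$
Letting $k\to\infty$ shows that $\rho=0$ above $s$.

(ii) Fix $x_0$ and sum (3.1) over the cells. The sets $Y_0$ form a family, so the right side tends to
$$-\lambda\int(x-x_0)\Phi'''\rho\le0.$$
The left side is nonnegative and hence tends to zero. Argue in the same way to the left of $x_0$. Then integrate in $x_0$, using (3.2) for domination.

(iii) Enlarge each of these cells by raising the top of $B_1$ to the top of $B$. By Lemma 2.1, the enlarged cell stays in the same bounded component.

Let $s_3$ be the top level of $B_2$. A point of the enlarged cell with $q>s_3$ has points of $U^*$ directly above and below it. Otherwise a vertical ray would make that component unbounded. Such a point is therefore trapped above $s_3$ by a path in $U^*$.

Apply (ii) to the cells over the base of $B_2$ times the level range of $B$. It shows that the limit of the enlarged family vanishes above $s_3$. Now use (i). ∎

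**Lemma 4.3.** *If a uniform sequence exists, then there is one, over some box $B$, in which each $\mathcal V_j$ is a single cell. This cell contains a ridge $U_j$ over a fixed box $I_1\times(s_1,t_2)\Subset B$. The family $U_j$ is not null, and*
$$\int_{\operatorname{hull}(U_j)\cap\{q_{U_j}=t_2\}}(1+q^2)\to0.\tag{4.2}$$

*Proof.* **1.** We first find ridges that carry area. Choose a box $I_1\times J_1\Subset B$ on which $\rho$ is bounded below, with $|I_1|$ very small compared with $|J_1|$. Fix a bump $\chi\ge0$ in $J_1$.

The cells over this box that stay away from the left end of $I_1$ are also cells over a box extended to the left. Their limit density $\rho'\le\rho$ vanishes on the extension. By (4.1), $\int\chi\rho'\,dt\le C|I_1|^2$. The same holds at the right end. Hence the cells whose projection is all of $I_1$ form a non-null family.

Fix interior levels $s_2>s_1>\sup J_1$, and enlarge these cells by raising the top to $s_2$. By Lemma 4.2(i), the cells over $B_1=I_1\times(s_1,s_2)$ contained in the enlarged ones form a non-null family.

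For each such cell $U$, Lemma 2.1 shows that $q_U=s_1$ on a connected open set spanning the strip. Thus $q_U$ cannot equal $s_2$ at both $y=\pm\infty$: a path through $U$ joining these ends would have to cross that set. The cells with value $s_1$ at both ends are null by Lemma 4.2(iii). Therefore the ridges over $B_1$ are not null.

**2.** Choose $B_1\Subset B_2\Subset B$. For a cell $U^*$ over $B_2$, the set $\{q_{U^*}>s_1\}$ has at most two unbounded components over $I_1$.

Each such component $T$ contains at most one ridge over $B_1$. Indeed, every ridge $U\subset T$ has $q_U>s_1$ on $T$. Suppose there are two, and follow a vertical line from the end not contained in $T$. At the first point where one truncation reaches the middle level, the other still equals $s_1$. This point belongs to $T$, a contradiction.

By Lemma 4.2(iii), we may thus select one ridge in each $U^*$ and retain a non-null family. Moreover, for every box $B'\subset B_2$ and $\phi\in C_c^\infty(B')$, uniformity gives
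$$\sum_{U\text{ over }B'}\Big|\int_U\phi(\pi)(F-\lambda)\Big|\to0.$$
Combine countably many of these conditions with summable weights, and average over the disjoint cells $U^*$. We obtain one $U_j^*$ for which the errors are $o(|U_j^*|)$ and whose selected ridge carries a fixed fraction of its area over a fixed compact subset of $B_1$.

Normalize $|U_j^*|=1$. By (2.4) and density, this sequence is uniform over $B_2$.

**3.** For $t$ slightly larger than $s_2$, let $U_j(t)$ be the cell over $I_1\times(s_1,t)$ containing the selected ridge. The integral of $1+q^2$ over its hull is increasing in $t$, and it is bounded by (3.5). By Helly's theorem these functions converge along a subsequence. Let $t_2$ be a continuity point of the limit, and put $U_j=U_j(t_2)$.

By Lemma 2.1, $q_{U_j}$ retains the value $s_1$ at one end. By Lemma 4.2(iii), it cannot have this value at both ends for large $j$. So $U_j$ is a ridge.

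The points in (4.2) that belong to the hull of $U_j(t_2-\eta)$ are trapped above $t_2-\eta$. Their contribution tends to zero by Lemma 4.2(ii). The remaining contribution is small as $\eta\to0$, by the choice of $t_2$. ∎

**Lemma 4.4.** *No uniform sequence exists.*

*Proof.* Let $U=U_j$ be as in Lemma 4.3. The substitution $v\mapsto-v(x,-y)$ preserves the sign of $F$, so we may assume that $U$ is increasing. Normalize so that $y,v,W$ are bounded on $U$.

**1. The limit.** Let $G$ be a weak limit of $\sigma_U[W^t]$, and let $\rho$ be the limit density of $U$. By (3.7),
$$\sigma_U[v-ty]\to G_t,\qquad\sigma_U[y]\to-G_{tt},\qquad G_{ttt}=-\rho,\qquad G_{xx}=-\lambda\rho.$$
Thus $G$ is smooth.

Choose a point where $\rho>0$. Normalize again on a box with half-sides $\ell^{3/2},\ell$ around it, scaling $y$ so that the density at the center is $1$. The Taylor terms $1,t,t^2,x,xt$ of $G$ can be removed by translating $y$, adding an affine function of $x$ to $v$, and adding an infinitesimal rigid motion to $(\omega,W)$. As $\ell\to0$, the rescaled function converges locally smoothly to
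$$G_0=-\frac{t^3}6-\frac{\lambda x^2}2.$$

Given a small $\tau>0$, fix $\ell$ so that the $C^3$ error is at most $\tau^3$ on a large fixed box. Constants below are independent of $\tau$.

**2. Thin ridges.** Let $B'=I'\times(t-\tau,t+\tau)$ be a natural box in this region, so that $|I'|\approx2\tau^{3/2}$. We claim that, for large $j$, there is a ridge $U'$ over $B'$ on which
$$y=t+O(\tau),\qquad v-ty=-\frac{t^2}2+O(\tau^2),\qquad W^t=G_0(x,t)+O(\tau^3).\tag{4.3}$$

Let $T$ be the unbounded component of $\{q_U>t-\tau\}$ over $I'$. The values $\sigma[1]$ of the cells over $B'$ in $T$ add up to $1$. Hence $T$ contains a ridge $U'$. By Lemma 2.1, $q_{U'}>t-\tau$ on $T$, so $U'$ is increasing. The cell over $2B'$ containing it has area at most $C\tau|I'|$.

At a level $s\in(t-\tau,t+\tau)$,
$$\sigma_U[h]-\sigma_{U'}[h]=-\int(1_{\{q_U>s\}}-1_{\{q_{U'}>s\}})\,h_y\,dy.$$
The integrand is supported in the union of
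$$\begin{aligned}A_1&=\{q_U>t-\tau\}\setminus T,\\A_2&=U\cap\{|q-t|<2\tau\},\\A_3&=\{q_{U'}=t+\tau,\ q_U\le t-2\tau\}.\end{aligned}$$
We estimate the integral of $1+(q-t)^2/\tau^2$ over these sets in the strip $I'\times\mathbb R$.

- On $A_1$ it tends to zero. For the part in $U$, use Lemma 4.2(iii) and the absence of concentration in the smooth ambient limit. For the rest, use (4.2).
- On $A_2$ it is at most $C\tau|I'|$.
- Points of $A_3$ are trapped below $t-\tau$. A trapping path runs vertically from $y=-\infty$ until it enters $U'$, and then through $T$ to $y=+\infty$. By (3.2), the integral over $A_3$ is at most $C\tau|I'|$.

For $h=y,\ v-ty,\ W^t$, respectively, it follows that
$$\frac1{|I'|}\int_{I'}|\sigma_U[h]-\sigma_{U'}[h]|\,dx\le C\tau,\quad C\tau^2,\quad C\tau^3.$$
By Lemma 3.2, applied at the size of $B'$, both $h|_{U'}$ and $\sigma_{U'}[h]$ are within the same respective errors of one affine function of $x$. Averaging in $s$ and testing in $x$ identifies that function by Step 1. This proves (4.3).

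**3. The contradiction.** Put $\tilde\omega=\omega-\lambda xy$ and $\tilde W=W+\lambda x^2/2$. If $\bar y$ is the mean height of two points, (3.4) becomes
$$\Delta=-[\tilde\omega][x]-\lambda\bar y[x]^2-[\tilde W][y]-\tfrac12[v]^2+o(1).\tag{4.4}$$

For points on the ridges (4.3) with $t=0$ and $|[x]|\le C\tau^{3/2}$, this reads
$$\Delta=-[\tilde\omega][x]+O(\tau^4).$$
Within the middle half of each such ridge, Theorem 3.1 gives $\Delta\le C\tau^4$. Choose $P_1,P_4$ on such ridges over $x=-2,2$. The chain used in Step 2 of Theorem 3.1 yields
$$\tilde\omega(P_4)-\tilde\omega(P_1)\ge-C\tau.\tag{4.5}$$

Now put $h=\lambda^{1/3}$. Choose $P_2,P_3$ over $x=-1,1$, on ridges (4.3) with $t=h$. At these two points,
$$(y,v,\tilde W)=(h,\ h^2/2,\ -h^3/6)+O(\tau).$$
Use $\Delta\ge0$ in (4.4) for the chords $P_1P_2$, $P_2P_3$ and $P_3P_4$. Adding the three inequalities gives
$$\tilde\omega(P_4)-\tilde\omega(P_1)\le-3\lambda h+\frac{h^4}{12}+C\tau.$$
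For small $\tau$ this contradicts (4.5). ∎

**Proposition 4.1.** *There are $\delta,r_0>0$ such that, for $r<r_0$, all data satisfying (2.1)–(2.2) obey $(F_\theta)$ for every $\theta\le r^c$.*

*Proof.* Otherwise there are counterexamples with $\delta_j,r_j\to0$. Choose $\theta_j\ge r_j^{2c}$ at which the bound fails while it holds for all $\theta\le\theta_j/2$. Normalize the offending cells to have area $1$.

The offending test functions converge uniformly along a subsequence. By (2.4), the resulting admissible sequence has $\gamma\ne0$. This contradicts Lemmas 4.1 and 4.4. ∎

From now on $\delta$ is fixed and $\alpha=\alpha_0$. We use two standard facts [2, 22].

First, $\int h\,\partial_i k$ extends continuously to $C_c^\beta\times C^\beta$ for $\beta>1/2$. On an interval of length $X$, Young's inequality reads
$$\Big|\int h\,dk\Big|\le C(\|h\|_\infty+X^\alpha[h]_\alpha)X^\alpha[k]_\alpha.\tag{4.6}$$
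Second, if $|f_r|\le Cr^{-s}$ locally and $0<s<\beta<1$, then $f$ acts continuously on $C_c^\beta$. In that dual norm, $f_r\to f$ at the rate $r^{\beta-s}$.

**Proof of Theorem 1.3.** Put
$$E=\tfrac12\big((\nabla v\otimes\nabla v)_r-\nabla v_r\otimes\nabla v_r\big).$$
The commutator estimates of [7] give $|E|\le Cr^{2\alpha}$ and $|\nabla E|\le Cr^{2\alpha-1}$. Since $3\alpha-2=-\varepsilon/2$, the functions $v_r,E,f_r$ satisfy (2.1)–(2.2) for small $r$ on every sufficiently small square, in any orientation. Here $f_r$ is cut off outside the square.

For a unit vector $e$, define $F_r^e\,dx\wedge dy=a\wedge d(\partial_ev_r)$. This depends linearly on $e$. In coordinates with $e=e_2$, and with $(p,q)=\nabla v_r$,
$$\int\psi F_r^e=\int\tfrac12q^2\,d\psi\wedge dp-\int\psi qf_r+O(r^{1/5}\|\psi\|_{C^1}).$$
The two facts above, with $\beta=11/20$, give a limit distribution $F^e$ with
$$\Big|\int\psi F_r^e-\langle F^e,\psi\rangle\Big|\le Cr^{1/20}\|\psi\|_{C^2},\qquad|F_r^e|\le r^{-\varepsilon}.\tag{4.7}$$

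**1.** Center $Q$ at a point $P_0$, with $e$ vertical. Suppose that $\partial_ev$ is nonconstant on each of the two vertical segments from $P_0$ halfway to $\partial Q$. We show that $F^e=0$ near $P_0$.

Let $\theta=r^c$ and $X=X(\theta)$, so that $d(\theta)=r^{19\varepsilon}$. Take a partition of unity by products $\eta(x)\phi(t)$, adapted to the concentric halves of natural boxes of size $\theta$.

Let $\psi$ be supported sufficiently near $P_0$. For small $r$, every component over these boxes that meets $\operatorname{supp}\psi$ is a cell. Indeed, it cannot pass the points above and below $P_0$ where the slope has a different value. These cells have bounded total area. It suffices to prove
$$\Big|\int_U\psi\,\eta(x)\phi(q)F\Big|\le Cr^\varepsilon|U|.\tag{4.8}$$

**Case 1.** Suppose $|U|\ge r^{2\varepsilon}X$. Let $R$ be the smallest rectangle with base $I$ containing $U$. If $t_0$ is the central level, then $|q-t_0|\le CX^\alpha$ on $R$.

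Take the first three primitives of $\phi$ that vanish below its support, and compose them with $q$ on $U$. Extend them by zero where $q_U$ has its lower value, and by the corresponding polynomials in $q$ where it has its upper value. We obtain smooth functions $Z_1,Z_2,Z_3$ on $R$ with
$$dZ_1=\phi(q)1_U\,dq,\qquad dZ_2=Z_1\,dq,\qquad dZ_3=Z_2\,dq,\qquad|Z_k|\le C\theta X^{(k-1)\alpha}.$$

Put $\zeta=\psi\eta$. By (2.1) and integration by parts, the integral in (4.8) equals $\int_R\zeta\,dp\wedge dZ_2$, up to $O(r^{-\varepsilon}\theta X+r^{1/5}\theta)$. Moreover,
$$\int_R\zeta\,dp\wedge dZ_2=-\int_R\zeta_{xx}Z_3-\int_R\zeta_yZ_2p_x-\oint_{\partial R}\zeta Z_2\,dp.$$
The first term is $O(\theta X^{2\alpha-1})$. The other two are $O(\theta X^{2\alpha})$, by (4.6) on horizontal segments. Finally,
$$\theta X^{2\alpha-2}=d(\theta)^{1/3}X^{-\varepsilon/3}\le r^{6\varepsilon}.$$
This proves (4.8) in Case 1.

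**Case 2.** Suppose $|U|<r^{2\varepsilon}X$. By (3.6), the vertical sections of $U$ over the concentric three-quarter box have length at most $Cr^{2\varepsilon}$.

Subdivide using natural boxes of size $\theta'=\theta^{11/10}$. Then $X(\theta')^\alpha=o(\theta)$. So every smaller cell meeting the support of $\eta\phi$ projects horizontally into one of these sections. Its height is therefore at most $Cr^{2\varepsilon}$.

Replacing $\psi$ by a constant on such a cell costs at most $Cr^\varepsilon$ times its area. What remains is controlled by $(F_{\theta'})$, since $d(\theta')=r^{17\varepsilon}$. Summing proves (4.8).

**2.** Let $Z$ be the support of $(F^{e_1},F^{e_2})$, and let $P_0\in Z$. By linearity, $P_0\in\operatorname{supp}F^e$ for all but at most two unit vectors $e$.

By Step 1, for each such $e$ the function $v$ agrees with its tangent plane on a segment of fixed length from $P_0$, in direction $e$ or $-e$. The set of directions of these segments is closed, and together with its opposite it covers the circle. It therefore contains an arc. Thus $v$ is affine on an open sector with vertex $P_0$, and this sector misses $Z$.

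If $Z\ne\emptyset$, Baire's theorem gives a nonempty relatively open part of $Z$ on which one fixed sector works. That part is locally contained in a Lipschitz graph. Cut off a test function to the $s$-neighborhood of this graph. By (4.7), its pairing with $F^e$ is at most
$$C(r^{-\varepsilon}s+r^{1/20}s^{-2}).$$
Taking $r=s^{60}$ and letting $s\to0$ gives a contradiction. Hence $F^e=0$ for every $e$.

**3.** By (2.1),
$$\int\varphi(P,\nabla v_r)(\det\nabla^2v_r-f_r)=\sum_{i=1}^2\int\varphi_{\xi_i}(P,\nabla v_r)F_r^{e_i}+O(r^{1/5}).$$
The coefficients on the right are bounded in $C^\alpha$. Mollify them at scale $s=r^{1/60}$ and use (4.7). The right side is then $O(r^{-\varepsilon}s^\alpha+r^{1/20}s^{-2})$, which tends to zero. Since $\varphi(\cdot,\nabla v_r)\to\varphi(\cdot,\nabla v)$ in $C^{11/20}$, (1.3) follows. ∎

**Proof of Theorem 1.1.** Let $n_j\to n$ in $C^{11/20}$, with $n_j$ of class $C^1$. Let $\beta$ be a smooth two-form on $S^2$, and let $\psi\in C_c^{1,\alpha}$ have small support. Writing $\beta$ locally as an exact form shows that $\int\psi\,n_j^*\beta$ has a limit. This limit is independent of the approximation and of $C^{1,\alpha}$ changes of parameters.

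First use the normals of $u_r$. Their metrics converge to $g$ in $C^1$ by the quadratic estimate of [7], so their connection forms converge uniformly. For the area form of $S^2$, the limit is therefore $\int\psi\kappa\,dA$.

Now write the surface locally as the graph of $v\in C^{1,\alpha}$. Put
$$\varrho(\xi)=(1+|\xi|^2)^{-3/2},\qquad k=\kappa\sqrt{1+|\nabla v|^2}.$$
Using the normals of the graphs of $v_r$, we obtain
$$\varrho(\nabla v_r)\det\nabla^2v_r\to k\quad\text{as distributions}.\tag{4.9}$$

Fix $P_0$ and set $\xi_0=\nabla v(P_0)$. We can write
$$dp\wedge dq=\frac{\varrho}{\varrho(\xi_0)}\,dp\wedge dq+d(b\,dq),$$
where $b(\xi)$ vanishes to second order at $\xi_0$. Pull this identity back and test it with the mollifier of radius $r$ centered at $P_0$. The first term is bounded by (4.9). The second is $O(r^{3\alpha-2})$ by the rescaled Young inequality. Thus $f=\operatorname{Det}\nabla^2v$ satisfies the hypothesis of Theorem 1.3.

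Comparing (1.3) and (4.9) gives $\varrho(\nabla v)f=k$, that is,
$$f=\kappa(1+|\nabla v|^2)^2.\tag{4.10}$$
Applying (1.3) once more shows that $\int\psi\,\varphi(n_j)\,n_j^*d\xi\to\int\psi\,\varphi(n)\kappa\,dA$ for every smooth $\varphi$. A partition of unity and the degree formula for $C^1$ maps now give (1.1). ∎

**Proof of Theorem 1.2.** Since $\alpha>1/2$, the map $n$ sends $C^1$ curves to null sets.

Let $V$ have piecewise smooth boundary, with $\kappa$ of one strict sign on $\overline V$. Test (1.1) with a nonnegative bump near a point of $n(V)\setminus n(\partial V)$. The degree at that point is nonzero and has the sign of $\kappa$. Hence $|n(\overline V)|\le\int_V|\kappa|\,dA$.

By approximation, (1.2) holds for compact subsets of $\{\kappa\ne0\}$. It remains to show that $n(\{\kappa=0\})$ is null.

The zeros of $\kappa$ at which some derivative of order at most five is nonzero lie on countably many smooth curves. Their image is null. To treat the other zeros, use a graph chart and a square grid of side $s$.

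Let $V$ be a grid square containing such a zero $P_0$. By (4.10), $|f|<\mu^2$ on $V$, where $\mu=Cs^3$. We claim that
$$\operatorname{dist}(\nabla v(P_0),\nabla v(\partial V))\le3\mu s.\tag{4.11}$$

Suppose not. By Theorem 1.3, the map
$$P\mapsto\nabla v(P)+\mu(P-P_0)^\perp$$
satisfies the degree formula with the positive Jacobian $f+\mu^2$. Its degree at $\nabla v(P_0)$ is thus at least $1$. By homotopy, $\nabla v$ has degree at least $1$ on the disk of radius $\mu s$ about that value. The degree formula then gives
$$\pi\mu^2s^2\le\int_V|f|\le\mu^2s^2,$$
a contradiction.

The grid has total length $O(s^{-1})$. By Hölder continuity, the $Cs^4$-neighborhood of its image has area at most
$$Cs^{-1}(s^4)^{2-1/\alpha}\le Cs^{1/3}.$$
Letting $s\to0$ in (4.11) completes the proof. ∎

**Proof of Theorem 1.4.** (i) Choose a small disk $V$ with $\int_V|\kappa|\,dA<1$. Take an immersion of $\Sigma$ that maps $V$ onto a round hemisphere, and scale it down until it is strictly short.

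For any sufficiently close map $u$, there is a set of directions $\xi$ of area at least $\pi$ for which $u\cdot\xi$ attains its maximum over $\overline V$ in the interior. At such a maximum $n=\pm\xi$.

The sets of maximum points corresponding to the two signs are disjoint, since $u(V)$ is not planar. If $u$ is isometric and of class $C^{1,\alpha_0}$, Theorem 1.2 gives $\pi\le\int_V|\kappa|\,dA$. This is a contradiction.

(ii) Let $K_\pm$ be the compact sets of points $P$ at which $u\cdot(\pm n(P))$ attains its maximum over $\Sigma$. They are disjoint, and
$$n(K_+)\cup(-n(K_-))=S^2.$$
Applying (1.2) to finer and finer triangulations shows that almost every fiber of $n$ is finite.

A point of $K_\pm$ in a finite fiber is an isolated critical point and a local extremum of a height function. The gradient of a $C^1$ function of two variables has index $1$ at such a point [1]. By (1.1), this is impossible where $\kappa<0$. Hence Theorem 1.2 gives
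$$4\pi\le\int_{K_+\cup K_-}\kappa^+\,dA.$$
If $\int_\Sigma\kappa^+dA=4\pi$, the closed set $K_+\cup K_-$ must contain $\{\kappa>0\}$. ∎
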